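\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\g{{\mathfrak g}}
\def\F{{\cal F}}
\def\ad{\mathop{\rm ad}}

\begin{document}
\begin{center}
{\LARGE{\bf Irreducible unitary modules of every integral level for toroidal Lie algebras, and the energy representation in dimension two}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

Let $G$ be a compact simple Lie group and $M$ a manifold of dimension $n$. When $M$ is a circle, the group Maps$(M,G)$ has irreducible projective unitary representations of every integral level. For $n\ge 2$ one wants irreducible representations that involve the whole of $M$ and carry a central extension. The classification theorems have found that the modules within their reach come from lower dimensions. For a torus, Eswara Rao [E] proved that the irreducible integrable modules of the toroidal Lie algebra $\tau$ with finite dimensional weight spaces are built by evaluation at finitely many points or along finitely many circles. In particular, none of them has a non-zero level spread uniformly over the torus ([E], Proposition 4.9). The larger categories of [GTW] again contain only modules of evaluation type, and positive energy representations are localized on one dimensional sets [JN].

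The classical representation that does involve all of $M$ is the energy representation, introduced in [I], [GGV1] and [AH]. It has level zero and depends on a coupling constant. Its irreducibility was proved for $n\ge5$ and $G=SU(2)$ in [I], for $n\ge4$ in [GGV2], and for $n\ge3$ in [AHT] and [W]. It is reducible for $n=1$ [AHT]. For $n=2$, irreducibility is proved in [AHT] and [W] when the roots are long enough, which is a restriction on the coupling constant. As far as we know, the remaining case has been open since then. (The claim of [S] covers every dimension, including the circle, and so cannot hold as stated.)

In this paper we prove three results. First, {\it the energy representation is irreducible in dimension two for every coupling constant} (Corollary 3.5). Secondly, let $M$ be compact with $n\ge2$, and let $c$ be a closed $1$-current with measure coefficients. Then {\it Maps$(M,G)$ has an irreducible projective unitary representation of level $c$ if and only if the homology class of $c$ is integral} (Theorem 4.4). Thirdly, {\it $\tau$ has irreducible unitary weight modules at all these levels} (Theorem 5.3). This includes the uniform levels, that is, the quasi-simple or minimal extended affine Lie algebras of [HT] attached to $\tau$.

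In section 1 we fix the terminology and recall why a level must be integral. In section 2 we attach a Fock module to any Hermitian form on the cotangent bundle. Real forms give the energy representation, and the imaginary part of the form produces a level.

Section 3 contains the main argument. We average products of two currents supported in balls of radius $r$. As $r\to0$, the normally ordered part stays bounded provided $n\ge2$, and it tends weakly to zero. The contraction that remains is a free field. Two such steps recover every creation and annihilation operator, and this determines all intertwining operators (Theorem 3.4). In section 4 we combine the Fock modules with affine highest weight modules to reach every integral level. In section 5 we add the degree derivations.

The earlier proofs study spectral measures of the abelian subgroup of maps into a maximal torus, and the condition on the roots enters there. Our argument uses the non-commutativity of $G$ instead. Approximating operators by quadratic expressions in generators is a method of Kosyak [K], developed for groups of infinite matrices. Representations built from a cocycle in Fock space go back to Araki [A], and the multiplier in section 2 is of the kind Mickelsson used for maps of a disc [M]. Our modules have infinite dimensional weight spaces, their root vectors are not locally nilpotent, and irreducibility is meant in the Hilbert space sense of (1.3). We do not classify all unitary modules.

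\section*{1 Section}

Let $G$ be compact, simple and simply connected, with Lie algebra $\mathfrak k$. Let $\g$ be the complexification and $X\mapsto\overline X$ the conjugation fixing $\mathfrak k$. Normalize the invariant form $(\,,\,)$ so that the highest root $\theta$ has $(\theta,\theta)=2$. Put $\langle X,Y\rangle=-(\overline X,Y)$. Hermitian forms are antilinear in the first variable.

Let $M$ be a smooth manifold without boundary. Put $\g_M=C_c^\infty(M,\g)$, and let $G_M$ be the group generated by the maps $\exp f$ with $f=\overline f\in\g_M$. Let ${\cal Z}_M$ be the space of compactly supported $1$-forms modulo differentials of compactly supported functions. The central extension $\widehat\g_M=\g_M\oplus{\cal Z}_M$ has the bracket
$$[f,f']^{\wedge}=[f,f']+\mbox{the class of }(df,f').$$

\paragraph*{(1.1) Levels.} A level is a real closed $1$-current $c$, that is, a real continuous functional on $1$-forms that vanishes on exact forms. A module has level $c$ if each $\alpha\in{\cal Z}_M$ acts by the scalar $c(\alpha)/2\pi i$. For example, an affine module of level $k$, pulled back along an oriented circle $\Gamma\subset M$, has level $k\Gamma$. For compact $M$ we call $c$ {\it integral} if its class lies in the image of $H_1(M,\Z)$ in $H_1(M,\R)$.

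\paragraph*{(1.2) Definition} A module $(V,\pi)$ is {\it unitary} if it has a positive definite Hermitian form with $\pi(f)^*=-\pi(\overline f)$. We write $\overline V$ for its completion. The module {\it lifts} if there is a strongly continuous projective unitary representation $U$ of $G_M$ on $\overline V$ with the following property. For every real $f$, the operator $\pi(f)$ is essentially skew-adjoint, and $e^{\pi(f)}=U(\exp f)$ up to a phase.

\paragraph*{(1.3) Definition} Let $T$ and $T'$ be operators on pre-Hilbert spaces $V$ and $V'$, having adjoints on the same spaces. A bounded operator $B:\overline V\to\overline{V'}$ {\it intertwines} $T$ with $T'$ if
$$\langle\Psi',BT\Psi\rangle=\langle T'^*\Psi',B\Psi\rangle\qquad(\Psi\in V,\ \Psi'\in V').$$
A unitary module is {\it irreducible} if the only bounded operators intertwining its action with itself are the scalars. Two modules are {\it inequivalent} if no non-zero bounded operator intertwines their actions.

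This is the notion of irreducibility of Powers [P]. If $V$ lifts and $B$ commutes with $U$, then differentiation shows that $B$ intertwines every $\pi(f)$ with itself. So an irreducible module that lifts gives an irreducible representation of the group.

\paragraph*{(1.4) Lemma} The pairs $(T,T')$ intertwined by a given $B$ form an algebra. Suppose that $B$ intertwines $T_r$ with $T'_r$, and that $T_r\Psi\to T\Psi$ and $T_r'^*\Psi'\to T'^*\Psi'$ weakly in the completions, for all $\Psi$ and $\Psi'$. Then $B$ intertwines $T$ with $T'$.

\paragraph*{Proof} For a product we have
$$\langle\Psi',BTS\Psi\rangle=\langle T'^*\Psi',BS\Psi\rangle=\langle S'^*T'^*\Psi',B\Psi\rangle.$$
For a limit, write the relation as $\langle B^*\Psi',T_r\Psi\rangle=\langle T_r'^*\Psi',B\Psi\rangle$. [QED].

\vskip 3mm
The next fact is well known; compare [PS] and [MN].

\paragraph*{(1.5) Lemma} Let $M$ be compact. If a non-zero unitary module of level $c$ lifts, then $c$ is integral.

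\paragraph*{Proof} Choose root vectors with $X_{-\theta}=-\overline{X_\theta}$ and $(X_\theta,X_{-\theta})=1$. For a smooth map $u:M\to U(1)$, the elements
$$X_\theta u,\qquad X_{-\theta}u^{-1},\qquad\theta^\vee+du/u$$
form an $sl_2$-triple in $\widehat\g_M$, which gives a homomorphism $SU(2)\to G_M$. The resulting projective representation of $SU(2)$ comes from a unitary one. Its generators differ from those given by $\pi$ by a character of $su(2)$, and such a character is zero. Hence $\pi(\theta^\vee)+c(du/2\pi iu)$ has integral spectrum. Comparing with $u=1$, we get $c(du/2\pi iu)\in\Z$. The forms $du/2\pi iu$ represent all of $H^1(M,\Z)$. [QED].

\section*{2 Section}

\paragraph*{(2.1) Definition} A {\it Hermitian density} $h$ is a locally integrable field of positive semi-definite Hermitian forms on $T^*M\otimes\C$, with values in densities. In coordinates it is a matrix $h^{ij}=\gamma^{ij}+ib^{ij}$, where $\gamma$ is real symmetric and $b$ is real antisymmetric. We identify densities that agree almost everywhere.

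For $\g$-valued $1$-forms put
$$\langle\xi,\eta\rangle=\int\sum_{i,j}h^{ij}\langle\xi_i,\eta_j\rangle\,dx.$$
Let $H=H_h$ be the Hilbert space obtained from the smooth compactly supported forms. By dominated convergence, bounded measurable forms with compact support define elements of $H$. For the same reason, the smooth forms supported outside a given closed null set are dense in $H$.

Let $\F_h=\bigoplus_{m\ge0}S^mH$ be the algebraic direct sum of the Hilbert symmetric powers, with vacuum vector $\Omega$. For a bounded form $\xi$ with compact support, let $a^+(\xi)$ be the creation operator and put $a^-(\xi)=a^+(\overline\xi)^*$. Both are linear in $\xi$. For $f\in\g_M$, let $J(f)$ be the derivation of $\F_h$ extending the pointwise operator $\ad f$ on $H$. Then $J(f)^*=-J(\overline f)$, and

\paragraph*{(2.2)}
$$[a^-(\eta),a^+(\xi)]=\langle\overline\eta,\xi\rangle,\qquad[J(f),a^\pm(\xi)]=a^\pm([f,\xi]).$$
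Also $[J(f),J(f')]=J([f,f'])$, and operators $a^\pm$ of the same sign commute. On $S^mH$ we have
$$\|a^+(\xi)\|\le\sqrt{m+1}\,\|\xi\|,\qquad\|a^-(\xi)\|\le\sqrt m\,\|\overline\xi\|,\qquad\|J(f)\|\le m\sup\|\ad f\|.$$
Define
$$\pi_h(f)=a^+(df)-a^-(df)+J(f),\qquad c_h(\alpha)=4\pi\int\sum_{i,j}b^{ij}\,\partial_i\alpha_j\,dx.$$
The number $c_h(\alpha)$ depends only on $d\alpha$, so $c_h$ is a level.

\paragraph*{(2.3) Proposition} $(\F_h,\pi_h)$ is a unitary module of level $c_h$, and it lifts.

\paragraph*{Proof} Clearly $\pi_h(f)^*=-\pi_h(\overline f)$. By (2.2) and the Leibniz rule,
\begin{eqnarray*}
[\pi_h(f),\pi_h(f')]-\pi_h([f,f'])&=&-\langle d\overline f,df'\rangle+\langle d\overline{f'},df\rangle\\
&=&2i\int\sum b^{ij}(\partial_if,\partial_jf')\,dx.
\end{eqnarray*}
For $\alpha=(df,f')$ we have $\sum b^{ij}\partial_i\alpha_j=-\sum b^{ij}(\partial_if,\partial_jf')$. So the right side equals $c_h(\alpha)/2\pi i$.

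For $g\in G_M$ put $\beta(g)=dg\,g^{-1}$. Then $\beta(gg')=\beta(g)+{\rm Ad}\,g\,\beta(g')$, and ${\rm Ad}\,g$ is unitary on $H$. Let $\rho(g)$ be the unitary operator that ${\rm Ad}\,g$ induces on Fock space. By the Weyl relations,

\paragraph*{(2.4)}
$$U(g)=\exp\big(a^+(\beta(g))-a^-(\beta(g))\big)\,\rho(g)$$
is a strongly continuous projective unitary representation. On $\F_h$, the derivative of $U(\exp sf)$ at $s=0$ is $\pi_h(f)$. The bounds in (2.2) show that every vector of $\F_h$ is analytic for $\pi_h(f)$. Hence $\pi_h(f)$ is essentially skew-adjoint for real $f$, and it generates $U(\exp sf)$ up to a phase. [QED].

\paragraph*{(2.5) Remark} Let $h$ be the real density of a Riemannian metric, multiplied by a positive constant or a positive function. Then (2.4) is a true representation, and it is the energy representation. Rescaling $h$ is the same as rescaling the lengths of the roots. The factor is the coupling constant.

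\section*{3 Section}

From now on $n\ge2$. We say that operators $T_r$ on $\F_h$ {\it converge} to $T$ as $r\to0$ if two conditions hold. They change the degree $m$ by at most two, and on each $S^mH$ they are uniformly bounded and tend to $T$ in the weak operator topology. The adjoints then converge too. So Lemma 1.4 applies to such limits, also after tensoring with the identity of a Hilbert space.

\paragraph*{(3.1)} Let $O\subset M$ be a coordinate domain, identified with a bounded open subset of $\R^n$. Let $w$ be an integrable function on $O$ with $w\ge{\rm tr}\,h$. Thus the pointwise norm of a form satisfies $|\xi|_h^2\le w|\xi|^2$, where $|\xi|$ is the Euclidean norm. Write $D(z,r)$ for the open ball. For $\lambda>0$ put
$$E_\lambda=\Big\{z\ :\ D(z,1/\lambda)\subset O,\ \ \int_{D(z,r)}w\,dx\le\lambda r^n\ \mbox{ for all }r\le1/\lambda\Big\}.$$
These compact sets increase with $\lambda$. By Lebesgue's differentiation theorem, their union has full measure in $O$.

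\paragraph*{(3.2) Lemma} Let $u$ be a bounded measurable function vanishing outside $E_\lambda$. For small $r>0$ and $z\in E_\lambda$ let
$$T_z=a^+(\xi_z)+a^-(\eta_z)+J(f_z),\qquad T'_z=a^+(\xi'_z)+a^-(\eta'_z)+J(f'_z).$$
Assume that the forms and functions are smooth, depend continuously on $z$, and are supported in $D(z,r)$. Assume also that the four forms are bounded by $C/r$ and the two functions by $C$, with $C$ independent of $z$ and $r$. Then
$$r^{1-n}\int u(z)\Big\{T_zT'_z-a^+([f_z,\xi'_z])-a^-([\eta_z,f'_z])-\langle\overline{\eta_z},\xi'_z\rangle\Big\}\,dz$$
converges to zero as $r\to0$.

\paragraph*{Proof} Fix $m$. Constants may depend on $m$, $\lambda$ and $u$, but not on $r$. Use (2.2) to move each $a^+$ to the left and each $a^-$ to the right. The three subtracted terms are exactly the commutators that arise. So the expression in braces is the sum of $J(f_z)J(f'_z)$ and eight terms of the form $a^+Z$ or $Za^-$, where $Z$ is one of the given operators $a^\pm$ or $J$.

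On $H^{\otimes m}$, the operator $J(f_z)J(f'_z)$ is multiplication by the sum of the matrices $\ad f_z(x_i)\ad f'_z(x_j)$, acting in the factors $i$ and $j$. For fixed $x_1,\dots,x_m$, this sum is bounded, and it vanishes outside a set of $z$ of measure $O(r^n)$. Hence its contribution has norm $O(r)$.

The adjoint of a term $Za^-$ is a term $a^+Z$ satisfying the same hypotheses. It therefore suffices to treat
$$R_r=r^{1-n}\int u(z)\,a^+(\xi_z)Z_z\,dz.$$

\paragraph*{Claim 1} $R_r$ is bounded on $S^mH$, uniformly in $r$.

For $z\in E_\lambda$, each of the forms, and each of their conjugates, has squared norm in $H$ at most
$$Cr^{-2}\int_{D(z,r)}w\,dx\le Cr^{n-2}.$$
Since $n\ge2$, the operators $Z_z$ are uniformly bounded on $S^mH$. Let $\Psi\in S^mH$ and put $\Psi_z=Z_z\Psi$. The creation operator is a multiple of tensor multiplication followed by symmetrization. So
\begin{eqnarray*}
\Big\|\int u(z)a^+(\xi_z)\Psi_z\,dz\Big\|^2&\le&C\,\Big\|\int u(z)\,\xi_z\otimes\Psi_z\,dz\Big\|^2\\
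&\le&C\int w(x)\Big(r^{-1}\int_{E_\lambda\cap D(x,r)}\|\Psi_z\|\,dz\Big)^2dx\\
&\le&Cr^{n-2}\int_{E_\lambda}\|\Psi_z\|^2\int_{D(z,r)}w(x)\,dx\,dz\\
&\le&Cr^{2n-2}\|\Psi\|^2.
\end{eqnarray*}
The third line uses the Cauchy-Schwarz inequality and Fubini's theorem. The factor $r^{1-n}$ in $R_r$ cancels the power of $r$. This proves Claim 1.

\paragraph*{Claim 2} $\langle\Psi',R_r\Psi\rangle\to0$ if $\Psi$ and $\Psi'$ are symmetric products of smooth compactly supported forms.

For a fixed such form $\alpha$ we have $\langle\xi_z,\alpha\rangle=O(r^{n-1})$, uniformly on $E_\lambda$. Thus $a^+(\xi_z)^*\Psi'$ is a combination of finitely many fixed symmetric products, with coefficients $O(r^{n-1})$. A matrix element of $Z_z$ between two fixed products is $O(r^{n-1})$ if $Z_z$ is an operator $a^\pm$, and is $O(r^n)$ if $Z_z$ is an operator $J$. Hence
$$\langle\Psi',R_r\Psi\rangle=O(r^{1-n}\,r^{n-1}\,r^{n-1})=O(r^{n-1}).$$
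This proves Claim 2. The symmetric products span a dense subspace of each $S^mH$, so the two claims prove the lemma. [QED].

\vskip 3mm
Put $P(\xi)=a^+(\xi)+a^-(\xi)$. Fix a real smooth function $\phi$ supported in $D(0,1/2)$, with $\int\phi\,dx=1$. Choose real smooth functions $\psi^0,\psi^1,\dots,\psi^n$ supported in $D(0,1)$, such that $\psi^0=1$ and $\psi^j=x_j$ on $D(0,1/2)$. Write $\phi_z(x)=\phi((x-z)/r)$, and define $\psi^j_z$ in the same way.

\paragraph*{(3.3) Proposition} Let $u$ be as in Lemma 3.2 and let $1\le j\le n$. Let $X,Y\in\g$ satisfy $(X,Y)=0$. As $r\to0$,
\begin{enumerate}
\item[(1)] $\displaystyle r^{1-n}\int u(z)\,\pi_h(X\phi_z)\,\pi_h(Y\psi^j_z)\,dz$ \ converges to \ $P([X,Y]\,u\,dx_j)$;
\item[(2)] $\displaystyle r^{-n}\int u(z)\,P(X\phi_z\,dx_j)\,\pi_h(Y\psi^0_z)\,dz$ \ converges to \ $a^-([X,Y]\,u\,dx_j)$.
\end{enumerate}

\paragraph*{Proof} We apply Lemma 3.2. In both cases the scalar term is a multiple of $(X,Y)$, so it vanishes.

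(1) Here $f_z=X\phi_z$, $\eta_z=-X\,d\phi_z$, $f'_z=Y\psi^j_z$ and $\xi'_z=Y\,d\psi^j_z$. Up to an operator converging to zero, the integral is therefore
$$a^+([X,Y]\,\omega^+_r)+a^-([X,Y]\,\omega^-_r),$$
where
$$\omega_r^+=r^{1-n}\int u(z)\,\phi_z\,d\psi^j_z\,dz,\qquad\omega_r^-=-r^{1-n}\int u(z)\,\psi^j_z\,d\phi_z\,dz.$$
The $l$-th components of these forms are convolutions of $u$ with the kernels $r^{-n}(\phi\,\partial_l\psi^j)(x/r)$ and $-r^{-n}(\psi^j\partial_l\phi)(x/r)$. Both kernels have integral $\delta_{jl}$. So $\omega_r^\pm$ are uniformly bounded, and they tend to $u\,dx_j$ at every Lebesgue point of $u$. By dominated convergence, they and their conjugates converge in the norm given by $h$. This gives (1).

(2) Take $\xi_z=\eta_z=r^{-1}X\phi_z\,dx_j$, $f_z=0$ and $f'_z=Y\psi^0_z$. The only term that remains is
$$a^-\Big([X,Y]\;r^{-n}\!\int u(z)\,\phi_z\,dz\ dx_j\Big).$$
It converges to $a^-([X,Y]\,u\,dx_j)$ for the same reason. [QED].

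\paragraph*{(3.4) Theorem} Let $\dim M\ge2$ and let $h,h'$ be Hermitian densities. Let $S\subset M$ be a closed null set, and let $K,K'$ be Hilbert spaces. Suppose that a non-zero bounded operator
$$B:\overline{\F_h\otimes K}\longrightarrow\overline{\F_{h'}\otimes K'}$$
intertwines $\pi_h(f)\otimes1$ with $\pi_{h'}(f)\otimes1$ for every $f\in\g_M$ supported outside $S$. Then $h=h'$, and $B=1\otimes B_0$ for a bounded operator $B_0:K\to K'$.

\paragraph*{Proof} Let $O$ be a relatively compact coordinate domain in $M\setminus S$ on which $w={\rm tr}\,h+{\rm tr}\,h'$ is integrable. With this $w$, Proposition 3.3 holds in both Fock modules, with the same sets $E_\lambda$ and the same test functions. We say that $B$ intertwines an operator if it intertwines its two versions.

By Lemma 1.4, $B$ intertwines the integrand in (3.3)(1). Hence it intertwines the integral, and then the limit $P([X,Y]\,u\,dx_j)$. Take $u=v\cdot1_{E_\lambda}$ with $v\in C_c^\infty(O)$, and let $\lambda\to\infty$. We find that $B$ intertwines $P([X,Y]\,v\,dx_j)$. The brackets $[X,Y]$ with $(X,Y)=0$ span a non-zero $G$-stable subspace of $\g$, so they span $\g$. Thus $B$ intertwines $P(\xi)$ for every smooth $\xi$ with compact support in $O$.

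It follows that $B$ intertwines the integrand in (3.3)(2). The same argument now shows that $B$ intertwines $a^-(\xi)$, and hence also $a^+(\xi)=P(\xi)-a^-(\xi)$. By a partition of unity, this holds for all smooth $\xi$ with compact support in $M\setminus S$. These forms are dense in both $H_h$ and $H_{h'}$.

For $\kappa\in K$ and $\Psi'\in\F_{h'}\otimes K'$ we have
$$\langle a^+(\overline\xi)\Psi',B(\Omega\otimes\kappa)\rangle=\langle\Psi',Ba^-(\xi)(\Omega\otimes\kappa)\rangle=0.$$
So $B(\Omega\otimes\kappa)=\Omega\otimes B_0\kappa$ for a bounded operator $B_0$. Let $T$ be a product of operators $a^\pm(\xi)$ on $\F_h$, and let $T'$ be the same product on $\F_{h'}$. The intertwining relation gives
$$B(T\Omega\otimes\kappa)=T'\Omega\otimes B_0\kappa.$$
The vectors $T\Omega$ span a dense subspace, so $B_0\ne0$. Taking $T=a^-(\overline\xi)a^+(\eta)$, we see that $h$ and $h'$ give the same value to $\langle\xi,\eta\rangle$. Hence $h=h'$ and $B=1\otimes B_0$. [QED].

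\paragraph*{(3.5) Corollary} If $\dim M\ge2$, the modules $\F_h$ are irreducible and pairwise inequivalent. In particular, the energy representation of a surface is irreducible for every Riemannian metric and every coupling constant.

\paragraph*{Proof} Take $K=K'=\C$ and $S=\emptyset$. [QED].

\paragraph*{(3.6) Corollary} Let $\dim M\ge2$ and let $h$ be real, smooth and positive definite. Let $\mu$ be the white noise measure on distributional connections $d-A$ for which $\langle A,\xi\rangle$ has variance $\|\xi\|^2/4$. Then $G_M$ acts ergodically on $\mu$ by gauge transformations.

\paragraph*{Proof} For real $\xi$ the operators $P(\xi)$ commute. The Wiener-Segal isomorphism $\overline{\F_h}\cong L^2(\mu)$ takes $P(\xi)$ to multiplication by $2\langle A,\xi\rangle$. By (2.4), conjugation by $U(g)$ acts on these functions by the substitution $A\mapsto g^{-1}Ag-g^{-1}dg$. Thus multiplication by a bounded gauge invariant function commutes with $U$. By Corollary 3.5 the function is constant. [QED].

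\paragraph*{(3.7) Remark} (1) The hypothesis $n\ge2$ is used in Claim 1 of Lemma 3.2, where the bound $r^{n-2}$ must not blow up. For $n=2$ that bound does not tend to zero, and this is why we use weak limits. On a circle, the trace of the holonomy is a non-constant invariant function, so Corollaries 3.5 and 3.6 both fail.

(2) For a semisimple compact group, the energy representation of the current algebra is the outer tensor product of those of the simple factors. So Corollary 3.5 holds in that case also.

\section*{4 Section}

In this section $M$ is compact, of dimension $n\ge2$. The currents $c_h$ are boundaries. We obtain the other homology classes from affine modules.

We use the following results of [GW] (see also [PS]). An irreducible integrable highest weight module $L(\Lambda)$ of the affine algebra of $\g$ is unitary. The action of polynomial loops extends by continuity to an action of smooth loops on a subspace $L(\Lambda)^{sm}$ of the completion, containing $L(\Lambda)$. This action lifts to the smooth loop group.

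\paragraph*{(4.1) Example} Let $\Gamma_1,\dots,\Gamma_l$ be disjoint parametrized circles embedded in $M$. Let $\Lambda_i$ be a dominant integral weight of level $k_i$. Let $\widehat\g_M$ act on $L(\Lambda_i)^{sm}$ by restriction to $\Gamma_i$. Put
$$L=\bigotimes_iL(\Lambda_i)^{sm},\qquad V(h,L)=\F_h\otimes L.$$
Then $V(h,L)$ is a unitary module of level $c_h+\sum k_i\Gamma_i$, and it lifts.

\paragraph*{(4.2) Proposition} $V(h,L)$ is irreducible. If $h\ne h'$, then $V(h,L)$ and $V(h',L')$ are inequivalent.

\paragraph*{Proof} Let $S$ be the union of all the circles involved. It is a closed null set, and currents supported outside $S$ act trivially on $L$ and $L'$. By continuity, an intertwining operator satisfies the hypothesis of Theorem 3.4 with $K=\overline L$ and $K'=\overline{L'}$. This proves the second statement.

It also shows that an operator intertwining $V(h,L)$ with itself has the form $1\otimes B_0$. Such an operator intertwines $\pi_h(f)\otimes1$ for all $f$. By subtraction, $B_0$ intertwines the action of $\g_M$ on $L$. Any loops prescribed on the $\Gamma_i$ extend to $M$, so $B_0$ intertwines each of the $l$ affine algebras. Let $v$ be the tensor product of the highest weight vectors. Then $B_0v$ is orthogonal to the images of all negative root vectors, so it is a multiple of $v$. Since $v$ generates a dense subspace, $B_0$ is a scalar. [QED].

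\paragraph*{(4.3) Lemma} Let $c'$ be a level with measure coefficients whose class in $H_1(M,\R)$ is zero. Then $c'=c_h$ for a positive definite Hermitian density $h$.

\paragraph*{Proof} Choose a Riemannian metric, and regard currents as forms with distribution coefficients. By hypothesis $d^*c'=0$, and $c'$ is orthogonal to the harmonic forms. Let ${\cal G}$ be the Green operator of the Hodge Laplacian. Then
$$c'=d^*\sigma,\qquad\sigma=d\,{\cal G}c'.$$
The operator $d\,{\cal G}$ has order $-1$, so its kernel is $O({\rm dist}(x,y)^{1-n})$. This bound is integrable in $x$, uniformly in $y$. As $c'$ is a measure, $\sigma$ is an integrable real $2$-form. In coordinates,
$$c'(\alpha)=\int\sum\sigma^{ij}\,\partial_i\alpha_j\,d{\rm vol}.$$
Define $b^{ij}dx=\sigma^{ij}\,d{\rm vol}/4\pi$. Let $\gamma$ be the density of the metric multiplied by $1+|\sigma|$. Then $h=\gamma+ib$ is integrable and positive definite, and $c_h=c'$. [QED].

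\paragraph*{(4.4) Theorem} Let $M$ be compact with $\dim M\ge2$, and let $c$ be a level with measure coefficients. The following are equivalent.
\begin{enumerate}
\item[(1)] $c$ is integral.
\item[(2)] There is a non-zero unitary module of level $c$ that lifts.
\item[(3)] There are uncountably many pairwise inequivalent irreducible unitary modules of level $c$ that lift, and on which no non-zero $f\in\g_M$ acts by a scalar.
\end{enumerate}

\paragraph*{Proof} Clearly (3) implies (2), and (2) implies (1) by Lemma 1.5.

Assume (1). The class of $c$ is represented by a sum $\Gamma$ of disjoint oriented embedded circles, possibly empty. For $n\ge3$ this follows from general position. For $n=2$ one also resolves the crossings in accordance with the orientation. Put a module of level one on each circle, and let $L$ be the tensor product. By Lemma 4.3, $c-\Gamma=c_h$ with $h$ positive definite. Then $V(h,L)$ has level $c$, and it is irreducible by Proposition 4.2.

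Adding a real positive density to $h$ leaves $c_h$ unchanged and gives an inequivalent module. Finally, suppose that $f$ acts by a scalar. Then $\pi_h(f)$ is a scalar, and so is its part $J(f)$ of degree zero. As $J(f)\Omega=0$, the operator $\ad f$ vanishes on $H$. Hence $f=0$. [QED].

\paragraph*{(4.5) Remark} The last condition in (3) shows that these modules do not factor through restriction to any proper closed subset of $M$. The theorem covers all smooth levels. It also allows an arbitrary real level on a circle that bounds. We leave open the levels that are distributions of higher order.

\section*{5 Section}

Let $M=(\R/2\pi\Z)^n$ with $n\ge2$. Put $t_j=e^{ix_j}$ and $A=\C[t_1^{\pm1},\dots,t_n^{\pm1}]$. The toroidal Lie algebra of [E] is
$$\tau=\g\otimes A\ \oplus\ {\cal Z}\ \oplus\ \sum_j\C d_j.$$
Here $\g\otimes A\oplus{\cal Z}$ is the polynomial part of $\widehat\g_M$. The space ${\cal Z}$ is spanned by the $t^mK_j$, where $K_j=dt_j/t_j$, and the $d_j$ are the degree derivations. A $\tau$-module is unitary if it satisfies the first condition of (1.2) and the $d_j$ are symmetric.

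Let $c$ be a level with measure coefficients, and put $\chi=c/2\pi i$. Then $c$ is integral exactly when the vector ${\bf k}=(\chi(K_1),\dots,\chi(K_n))$ lies in $\Z^n$. Assume that it does.

\paragraph*{(5.1) Example} If ${\bf k}\ne0$, write ${\bf k}=k{\bf k}_0$ with $k>0$ and ${\bf k}_0$ primitive. Let $\Gamma$ be the circle $s\mapsto s{\bf k}_0$, and let $L=L(\Lambda)$ have level $k$. If ${\bf k}=0$, take $k=0$ and $L=\C$, and omit $\Gamma$. By Lemma 4.3, choose $h$ with $c=c_h+k\Gamma$.

Since $n\ge2$, there is a non-zero $p\in\Z^n$ orthogonal to ${\bf k}$. Put
$$\nu(m)=\int t^m\sum h^{ij}p_ip_j\,dx\qquad(m\in\Z^n).$$
We require that $\nu(m)\ne0$ for each of the $n$ standard basis vectors $m$. To arrange this, add $\epsilon\,(2n+\sum_l\cos x_l)\,\delta^{ij}$ to $h^{ij}$. This does not change $c_h$, and all but finitely many $\epsilon>0$ will do.

The space $V=\F_h\otimes L$ is a module for $\g\otimes A\oplus{\cal Z}$. Denote the action by $\pi$. As in section 3 of [E], form the loop module
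$$\widetilde V=V\otimes A.$$
An element $y$ of degree $m$ acts by $\pi(y)\otimes t^m$, and $d_j$ acts by $1\otimes t_j\,\partial/\partial t_j$. Declare the monomials to be orthonormal. Then $\widetilde V$ is a unitary $\tau$-module. It is a weight module, because the constant Cartan subalgebra of $\g$ is diagonalizable on $L$ and on each $S^mH$.

\paragraph*{(5.2) Lemma} Let $(X,Y)=1$ and $m\in\Z^n$. Put
$$T_N=N^{-2}\,\pi(Xt^{m-Np})\,\pi(Yt^{Np}).$$
For every $\Psi\in V$, as $N\to\infty$, we have $T_N\Psi\to\nu(m)\Psi$ and $T_N^*\Psi\to\overline{\nu(m)}\Psi$ weakly in $\overline V$.

\paragraph*{Proof} The function $t^p$ equals $1$ on $\Gamma$. So the two currents act on $L$ by operators that do not depend on $N$. Their operators $J$ are uniformly bounded on each symmetric power. Put
$$\xi_N=N^{-1}X\,dt^{m-Np},\qquad\xi'_N=N^{-1}Y\,dt^{Np}.$$
These forms and their conjugates are bounded in $H$, and they tend weakly to zero by the Riemann-Lebesgue lemma. Hence $a^-(\xi_N)$ and $a^-(\xi'_N)$ tend strongly to zero on each symmetric power. So do the adjoints of $a^+(\xi_N)$ and $a^+(\xi'_N)$. Therefore, up to vectors tending to zero in norm,
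$$T_N\Psi=a^+(\xi_N)a^+(\xi'_N)\Psi-\langle\overline{\xi_N},\xi'_N\rangle\Psi.$$
The first term is bounded and tends weakly to zero. For the second,
$$-\langle\overline{\xi_N},\xi'_N\rangle=\int t^m\sum h^{ij}\,(p_i-m_i/N)\,p_j\,dx\longrightarrow\nu(m).$$
The same computation applies to $T_N^*$. [QED].

\paragraph*{(5.3) Theorem} Let $n\ge2$, and let $c$ be any integral level with measure coefficients on the $n$-torus. Then $\widetilde V$ is an irreducible unitary weight module for $\tau$. An element $z\in{\cal Z}$ of degree $m$ acts on it by $\chi(z)\,t^m$.

\paragraph*{Proof} Only irreducibility remains to be proved. Let $B$ intertwine the action of $\tau$ with itself. Since it intertwines the $d_j$, it preserves each subspace $\overline V\otimes t^m$. By Lemmas 1.4 and 5.2, it commutes with $\nu(m)\,(1\otimes t^m)$ for every $m$. Hence it commutes with $1\otimes t_1,\dots,1\otimes t_n$. It follows that $B=B_1\otimes1$, where $B_1$ intertwines the action of $\g\otimes A$ on $V$.

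For $\Psi\in V$, the vector $\pi(f)\Psi\in\overline V$ is defined for all smooth $f$ and depends continuously on $f$. Trigonometric polynomials are dense in $\g_M$. So $B_1$ intertwines $\pi_h(f)\otimes1$ for every smooth $f$ supported outside $\Gamma$. By Theorem 3.4, $B_1=1\otimes B_0$. As in Proposition 4.2, $B_0$ intertwines the affine algebra on $L$, and it is therefore a scalar. [QED].

\paragraph*{(5.4) Remark} Take the uniform level
$$c(\alpha)=(2\pi)^{1-n}\int\sum_jk_j\alpha_j\,dx,\qquad k_j\in\Z.$$
Then $K_j$ acts on $\widetilde V$ by $k_j$, and all of ${\cal Z}$ in non-zero degree acts trivially. So the minimal extended affine Lie algebra
$$\g\otimes A\ \oplus\ \sum_j\C K_j\ \oplus\ \sum_j\C d_j$$
has irreducible unitary weight modules at every level $(k_1,\dots,k_n)\in\Z^n$. By Proposition 4.9 of [E], it has no irreducible integrable module with finite dimensional weight spaces at any non-zero level.

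At the other extreme, one may choose $c$ so that the degrees of its non-zero Fourier coefficients span $\Z^n$. The central operators on $\widetilde V$ then have degrees of full rank $n$. Theorem 4.5 of [E] excludes this when the weight spaces are finite dimensional.

\newpage
\begin{center}
{\bf References}
\end{center}
\begin{enumerate}
\item[{[A]}] Araki, H. {\it Factorizable representation of current algebra}. Publ. RIMS Kyoto, 5, 361-422 (1970).
\item[{[AH]}] Albeverio, S. and H{\o}egh-Krohn, R. {\it The energy representation of Sobolev-Lie groups}. Compositio Math., 36, 37-51 (1978).
\item[{[AHT]}] Albeverio, S., H{\o}egh-Krohn, R. and Testard, D. {\it Irreducibility and reducibility for the energy representation of the group of mappings of a Riemannian manifold into a compact semisimple Lie group}. J. Funct. Anal., 41, 378-396 (1981).
\item[{[E]}] Eswara Rao, S. {\it Classification of irreducible integrable modules for toroidal Lie algebras with finite dimensional weight spaces}. J. Algebra, 277, 318-348 (2004); arXiv:math/0209060.
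\item[{[GGV1]}] Gelfand, I.M., Graev, M.I. and Vershik, A.M. {\it Representations of the group of smooth mappings of a manifold $X$ into a compact Lie group}. Compositio Math., 35, 299-334 (1977).
\item[{[GGV2]}] Gelfand, I.M., Graev, M.I. and Vershik, A.M. {\it Representations of the group of functions taking values in a compact Lie group}. Compositio Math., 42, 217-243 (1981).
\item[{[GTW]}] Guo, H., Tan, S. and Wang, Q. {\it Some categories of modules for toroidal Lie algebras}. arXiv:1309.1530.
\item[{[GW]}] Goodman, R. and Wallach, N.R. {\it Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}. J. reine angew. Math., 347, 69-133 (1984).
\item[{[HT]}] H{\o}egh-Krohn, R. and Torr\'esani, B. {\it Classification and construction of quasisimple Lie algebras}. J. Funct. Anal., 89, 106-136 (1990).
\item[{[I]}] Ismagilov, R.S. {\it On unitary representations of the group $C_0^\infty(X,G)$, $G=SU_2$}. Mat. Sbornik, 100, 117-131 (1976).
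\item[{[JN]}] Janssens, B. and Neeb, K.-H. {\it Positive energy representations of gauge groups I: Localization}. Memoirs of the European Mathematical Society (2024).
\item[{[K]}] Kosyak, A.V. {\it Regular, quasi-regular and induced representations of infinite-dimensional groups}. EMS Tracts in Mathematics (2018).
\item[{[M]}] Mickelsson, J. {\it Kac-Moody groups, topology of the Dirac determinant bundle, and fermionization}. Comm. Math. Phys., 110, 173-183 (1987).
\item[{[MN]}] Maier, P. and Neeb, K.-H. {\it Central extensions of current groups}. Math. Ann., 326, 367-415 (2003).
\item[{[P]}] Powers, R.T. {\it Self-adjoint algebras of unbounded operators}. Comm. Math. Phys., 21, 85-124 (1971).
\item[{[PS]}] Pressley, A. and Segal, G. {\it Loop groups}. Oxford University Press (1986).
\item[{[S]}] Shimada, Y. {\it On irreducibility of the energy representation of the gauge group and the white noise distribution theory}. Infin. Dimens. Anal. Quantum Probab. Relat. Top., 8 (2005).
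\item[{[W]}] Wallach, N.R. {\it On the irreducibility and inequivalence of unitary representations of gauge groups}. Compositio Math., 64, 3-29 (1987).
\end{enumerate}

\end{document}
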